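\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\sm}{\smallsetminus}
\newcommand{\vre}{\varepsilon}
\newcommand{\dd}{\mathbf{d}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title{Polynomial Bernoulli flows on spheres and three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\geq 3$ we construct a divergence-free polynomial vector
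field on the round sphere $S^n$ whose flow is Bernoulli, and a polynomial
vector field on $\R^n$ for which almost every trajectory is dense. Every
compact connected orientable nonsingular real algebraic set of dimension
three also carries a polynomial Bernoulli flow.
\end{abstract}

\maketitle

\section{Introduction}
A basic problem of smooth ergodic theory is to decide which manifolds
carry an ergodic volume-preserving system of a given regularity. In the
$C^\infty$ category the topology is no obstacle. Every closed connected
manifold of dimension at least three carries an ergodic flow \cite{An2},
and even a Bernoulli flow \cite{HPT}; see \cite{BFK} for
diffeomorphisms. These constructions use functions which are flat along a
large set. The real-analytic case is harder. Analytic examples include
the Bernoulli surface maps of Gerber \cite{Ger}, the Bernoulli geodesic
flows on $S^2$ of Burns and Gerber \cite{BuGe}, the uniquely ergodic maps
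of odd spheres of Fayad and Katok \cite{FaKa}, and the pseudo-rotations of
Berger \cite{Be}. We refer to the introduction of \cite{FaKa} for a
discussion of the problem.

This paper concerns the same problem for {\em polynomial} vector fields.
If a manifold carries an open set of ergodic flows, polynomial examples
can be sought by approximation. This fails already on $S^3$: a robustly
transitive volume-preserving flow in dimension three is Anosov
\cite{ArMa}, and $S^3$ has no Anosov flow. The limiting procedures of
\cite{FaKa, Be} do not stay within polynomials. We have not found in the
literature an ergodic polynomial flow on a sphere of dimension at least
three, or a polynomial vector field on $\R^3$ with a dense trajectory. We
construct both.

To state the results, call a vector field or a differential form on
$M\subset\R^d$ {\em polynomial} if it is the restriction of one with
polynomial coefficients. A flow is {\em Bernoulli} if its time-one map is
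isomorphic to a Bernoulli shift; it is then ergodic, mixing and of positive
entropy. It is {\em hyperbolic} if its only vanishing Lyapunov exponent is
the one in the flow direction. We consider three-dimensional spaces
$(M,\mu)$ of two types.
\begin{itemize}
\item[(C)] $M$ is a closed connected oriented smooth $3$-manifold embedded
in some $\R^d$, and $\mu$ is a smooth volume form. We put $f=\varpi=1$.
\item[(B)] $M=\{f_1\geq 0,\ldots,f_r\geq 0\}\subset\R^3$ is compact, where
the $f_j$ are concave polynomials which are all positive at some point.
We fix numbers $a_j\geq0$, and put $f=\prod f_j$,
$\varpi=\prod f_j^{a_j}$ and $\mu=\varpi\,dx_1\wedge dx_2\wedge dx_3$.
\end{itemize}

\begin{thm}\label{thm: main}
Let $(M,\mu)$ be of type {\rm (C)} or {\rm (B)}. There is a polynomial
$1$-form $\Gamma$ such that the vector field $X$ defined by
\begin{equation}\label{eq: X}
\iota_X\mu=d(\varpi f^2\,\Gamma)
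\end{equation}
generates a hyperbolic Bernoulli flow on $(M,\mu)$. If the $f_j$ have
rational coefficients, and always in type {\rm (C)}, one can take $\Gamma$
with rational coefficients.
\end{thm}

Passing to compact group extensions, we reach all higher dimensions:

\begin{thm}\label{thm: spheres}
Let $n\geq3$.
\begin{itemize}
\item[(i)] There is a polynomial vector field on the unit sphere $S^n$,
with integer coefficients, whose flow preserves the round volume and is
Bernoulli.
\item[(ii)] There is a polynomial vector field on $\R^n$, with integer
coefficients, such that all but at most two trajectories are defined for
all times, and whose flow preserves a finite measure
$(1+|x|^2)^{-D}dx$ and is ergodic. In particular, Lebesgue almost every
trajectory is dense in $\R^n$.
\end{itemize}
\end{thm}

\begin{remark}
\begin{enumerate}
\item
By the Poincar\'e--Bendixson theorem, Theorem \ref{thm: spheres} is false
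for $n=2$.
\item
Away from a link $L$, our three-dimensional flows are time changes of
Anosov flows on another manifold. Each component of $L$ consists of two
equilibria and two orbits joining them. Ergodicity survives perturbations
which vanish to high order on $L$, but a general polynomial approximation
is not of this kind. The main point is that the required behavior along
$L$ is expressed by one algebraic formula, \eqref{eq: formula} below,
whose ingredients can be perturbed freely.
\item
Obtaining analytic examples from stability under constrained perturbations
is an idea of \cite{Ger, BuGe}. A volume-preserving surgery which creates
equilibria was recently used by Jiang and Zhang \cite{JiZh} to construct a
smooth exponentially mixing flow on the three-torus. Group extensions were
used to raise the dimension in \cite{BFK}.
\item
The Bernoulli property comes from the logarithmic delay of orbits which
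pass near an equilibrium. Such a delay is also responsible for mixing of
the Lorenz attractor \cite{LMP}. We exploit it through a density point
argument, of the kind used to produce essential values of cocycles in
\cite{Sch, HuWe}.
\item
We obtain no bound on the degrees. In dimension at least four we treat
spheres, balls and Euclidean spaces; the case of an arbitrary real
algebraic manifold remains open.
\end{enumerate}
\end{remark}

\subsection{Applications}
Theorem \ref{thm: main} applies to any embedding of $M$, so it settles the
problem for all orientable algebraic manifolds of dimension three.

\begin{cor}\label{cor: algebraic}
Let $M\subset\R^d$ be a compact connected orientable nonsingular real
algebraic set of dimension three. Then there is a polynomial vector field
tangent to $M$ whose flow preserves a real-analytic volume form and is
hyperbolic and Bernoulli.
\end{cor}

Polynomial incompressible flows in a bounded container are a standard
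model for chaotic advection, see \cite{BaMo}. Our method is compatible
with the no-slip boundary condition.

\begin{cor}\label{cor: noslip}
Let $\Omega$ be a body of type {\rm (B)} in $\R^3$, for instance a convex
polyhedron or a finite circular cylinder, or let $\Omega$ be the unit ball
of $\R^n$, $n\geq3$. There is a divergence-free polynomial vector field,
vanishing on $\partial\Omega$, whose flow on $\Omega$ is Bernoulli with
respect to Lebesgue measure.
\end{cor}

\section{Background}
We collect here the known results which enter the proofs, together with
three elementary propositions. The letters $c,C$ denote positive constants
which may change from line to line.

\subsection{Anosov flows}
Throughout the paper, $N$ is the unit tangent bundle of a fixed closed
orientable hyperbolic surface, $Y_0$ is the geodesic vector field,
$\alpha_0$ is the canonical contact form, and
$\nu=\alpha_0\wedge d\alpha_0$. Thus $\alpha_0(Y_0)=1$ and
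$\iota_{Y_0}\nu=d\alpha_0$.

\begin{prop}[\cite{An1, HuKa}]\label{prop: Anosov}
Let $Y$ be a $\nu$-preserving $C^3$ vector field which is sufficiently
$C^1$-close to $Y_0$. Its flow $\psi_t$ is Anosov and ergodic, and has
positive entropy. Its weak stable and weak unstable foliations are $C^1$,
and their tangent planes are uniformly close to those for $Y_0$.
\end{prop}

Given a $C^3$ map $B:N\to\so(k)$, define $U_t(x)\in\SO(k)$ by
$\frac{d}{dt}U_t(x)=B(\psi_tx)U_t(x)$ and $U_0(x)=I$. The {\em extension}
of $\psi_t$ by $B$ is the flow $(x,g)\mapsto(\psi_tx,U_t(x)g)$ on
$N\times\SO(k)$.

\begin{prop}[Brin \cite{Br}]\label{prop: Brin}
If the extension is not ergodic, there are a nontrivial irreducible
unitary representation $\pi$ of $\SO(k)$, and a continuous map $F$ from
$N$ to the unit vectors of $\pi$, such that
$F(\psi_tx)=\pi(U_t(x))F(x)$ for all $x$ and $t$.
\end{prop}

Indeed, the Peter--Weyl theorem gives a measurable $F$, and the Hopf
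argument shows that it has a continuous version.

\subsection{The Bernoulli property}
\begin{prop}\label{prop: Bernoulli}
\begin{itemize}
\item[(i)] A smooth flow on a closed manifold, possibly with equilibria,
is Bernoulli with respect to any absolutely continuous invariant
probability measure which is hyperbolic and weakly mixing.
\item[(ii)] A weakly mixing compact group extension of a Bernoulli flow is
Bernoulli. A nontrivial factor of a Bernoulli flow is Bernoulli.
\end{itemize}
\end{prop}

Item (i) goes back to Pesin, see \cite{BaPe}. An absolutely continuous
hyperbolic measure is an SRB measure, so in the stated generality (i) is
contained in \cite[Theorem A]{LuYa}. Item (ii) consists of theorems of
Rudolph \cite{Ru} and Ornstein \cite{Or}, applied to time-one maps.

\subsection{Links}
\begin{prop}\label{prop: surgery}
Any closed connected oriented $3$-manifold $\widehat M$ contains a
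nonempty oriented framed link $L$, whose total homology class is zero,
such that surgery on $L$ produces $N$.
\end{prop}

\begin{proof}
By the Lickorish--Wallace theorem, $N$ is obtained by surgery on some
framed link $L_0$; orient it. Add a framed knot representing $-[L_0]$, and
a small meridian of that knot with framing zero. These two surgeries
cancel. See \cite[Chapter 5]{GoSt} for both facts.
\end{proof}

\begin{prop}\label{prop: position}
Any nonempty framed link in $N$ is isotopic to a link $\Sigma$ with the
following properties. The field $Y_0$ is nowhere tangent to $\Sigma$ and
defines its framing. The integral of $\alpha_0$ over each component
vanishes. Some arc of $\Sigma$ is transverse to both weak foliations of
$Y_0$.
\end{prop}

\begin{proof}
First make the link Legendrian \cite[\S3.3]{Gei}. Then $Y_0$ is nowhere
tangent to it and the integrals vanish. Reserve an arc in each component.
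Since $d\alpha_0$ is an area form transverse to the flow, $C^1$-small
deformations of this arc change the integral of $\alpha_0$ by any amount
in a fixed interval around zero.

Away from these arcs, consider a small flow box and the projection of the
link along the flow. Inserting a curl in this projection changes the
framing given by $Y_0$ by $\pm1$, with a sign of our choice. Insert curls,
at least one of each sign, to obtain the required framing. The tangent of
a curl makes a full turn, so it is somewhere transverse to both
foliations. If the curls are small enough, their effect on the integrals
can be cancelled on the reserved arcs.
\end{proof}

\subsection{Convex bodies}
Put $\rho=\varpi^{1/2}f$. In type (B) we translate so that $f_j(0)>0$ for
all $j$; the translation can be taken rational. A smooth object on $M$
then means the restriction of a smooth object on $\R^3$. We have
$cf^{C}\leq\rho\leq Cf$ on $M$.

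\begin{prop}\label{prop: collar}
In type {\rm (B)}, the map $x\mapsto\rho(x)x$ is a diffeomorphism from a
neighborhood of $\partial M$ in $\inte M$ onto a punctured ball around
$0$. The derivatives of its inverse of order at most $5$, evaluated at
$\rho(x)x$, are $O(f(x)^{-C})$.
\end{prop}

\begin{proof}
Concavity gives $x\cdot\nabla\log f_j\leq1-f_j(0)/f_j(x)$. Hence
$x\cdot\nabla\log\rho\leq-2$ near $\partial M$. So along each ray from the
origin, $|x|\rho(x)$ decreases strictly to zero as $x$ approaches
$\partial M$. The Jacobian of the map is
$\rho^3(1+x\cdot\nabla\log\rho)$, which is at least $\rho^3$ in absolute
value. The derivatives of the map of order at most $5$ are $O(f^{-5})$.
The assertions follow.
\end{proof}

\section{From an Anosov flow to a polynomial flow}\label{section: main}
This section contains the proof of Theorem \ref{thm: main}. We first
transport the geodesic flow to $M$. We then show that perturbations which
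vanish to high order on the singular set give Bernoulli flows. Finally we
show that such a perturbation can be made polynomial, after a change of
coordinates.

In type (C) all references to $\partial M$ and to the point $P$ below
should be ignored. We put $\kappa=x_1dx_2-x_2dx_1$ in type (B), and
$\kappa=0$ in type (C).

\subsection{The model}
\begin{lem}\label{lem: model}
There are nonempty links $L\subset\inte M$ and $\Sigma\subset N$, a point
$P\in N\sm\Sigma$, a smooth $1$-form $\alpha$ on $N$ with
$d\alpha=d\alpha_0$, a smooth function $w_0:M\to\C$, and a diffeomorphism
$$\Phi:M^\circ=\inte M\sm L\longrightarrow N\sm Z,\qquad
Z=\Sigma\cup\{P\},$$
with the following properties.
\begin{itemize}
\item[(a)] Near each component of $\Sigma$ there are coordinates
$(\varphi,t,y)\in S^1\times\R^2$ in which $\Sigma=\{t=y=0\}$,
$Y_0=\partial_t$ and $\alpha=y\,d\varphi$. Near the corresponding
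component of $L$ there are coordinates $(z,s)\in\C\times S^1$ in which
$L=\{z=0\}$, and $\Phi$ is given by
\begin{equation}\label{eq: Phi}
\varphi=\arg z,\qquad t+iy=|z|^2e^{is}.
\end{equation}
\item[(b)] There are coordinates $u$ centered at $P$ in which
$\alpha=u_1du_2-u_2du_1$, and $\Phi(x)=\rho(x)x$ near $\partial M$.
\item[(c)] The zero set of $w_0$ is $L$. We have $w_0=1$ near
$\partial M$, and $w_0=ze^{-iks}$ near each component of $L$, for an
integer $k$ depending on the component.
\item[(d)] Some arc of $\Sigma$ is transverse to both weak foliations of
$Y_0$.
\end{itemize}
\end{lem}

\begin{proof}
In type (C) let $\widehat M=M$. In type (B) let $\widehat M$ be the
one-point compactification of $\inte M$, with the chart of Proposition
\ref{prop: collar} at the added point. Take $L\subset\inte M$ from
Proposition \ref{prop: surgery}. Then $\widehat M$ is recovered from $N$
by surgery on the dual framed link, with $L$ as the union of the cores.
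Move the dual link to a link $\Sigma$ as in Proposition
\ref{prop: position}. This gives (d).

Each component of $\Sigma$ lies in an annulus transverse to $Y_0$. On this
annulus $d\alpha_0$ is an area form, so there are coordinates with
$d\alpha_0=dy\wedge d\varphi$ and $\Sigma=\{y=0\}$. Extend them by the
flow. The form $\alpha_0-y\,d\varphi$ is closed and its period vanishes,
so it is exact near $\Sigma$.

Attach solid tori to $N\sm\Sigma$ by \eqref{eq: Phi}. The meridian
$\{|z|=\mathrm{const},\ s=0\}$ is sent to a push-off of $\Sigma$ along
$Y_0$. So this is the surgery which produces $\widehat M$, and we obtain a
diffeomorphism $\Phi:\widehat M\sm L\to N\sm\Sigma$ satisfying
\eqref{eq: Phi}.

In type (B) let $P$ be the image of the added point. Choose flow box
coordinates at $P$ with $d\alpha_0=2\,du_1\wedge du_2$, and choose the sign
of $u_3$ so that $\Phi$ preserves the orientations of the two charts. An
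isotopy supported near $P$ makes $\Phi$ the identity in these charts.
Subtracting from $\alpha_0$ the differential of a function which extends
the local primitives, we get $\alpha$ as in (a) and (b).

The substitution $(\varphi,y,z,s)\mapsto(-\varphi,-y,\bar z,-s)$ preserves
(a). So we may assume that $z$ gives the positive orientation to the
meridians of the oriented link $L$. As $L$ is null-homologous, it has a
Seifert surface in $\inte M$. The dual map $M\sm L\to S^1$ can be chosen
equal to $1$ near $\partial M$, and to $e^{i(\arg z-ks)}$ near each
component of $L$. Multiplying it by a positive function which equals $|z|$
near $L$ and $1$ near $\partial M$, we get $w_0$.
\end{proof}

Replacing $\mu$ by $-\mu$ only reverses time, so we assume that $\Phi$
preserves orientation. Put $\gamma_0=\Phi^*\alpha$. Then
\begin{equation}\label{eq: gamma0}
\gamma_0=\sin s\,\im(\bar z\,dz)\ \text{ near }L,\qquad
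\gamma_0=\rho^2\kappa\ \text{ near }\partial M.
\end{equation}
In particular $\gamma_0/\rho^2$ extends smoothly to $M$. Put
$$q=f|w_0|^2\ \text{ on }M,\qquad \delta=\dist(\cdot,Z)\ \text{ on }N.$$
By \eqref{eq: Phi} and Proposition \ref{prop: collar}, we have
$cq^C\leq\delta\circ\Phi\leq Cq$ on $M^\circ$, and
\begin{equation}\label{eq: growth}
\text{the derivatives of $\Phi^{-1}$ of order at most $5$ are }
O(\delta^{-C}).
\end{equation}

\subsection{Flat perturbations}\label{subsection: flat}
\begin{prop}\label{prop: flat}
There are an integer $\ell\geq1$ and a number $\vre_0>0$ with the
following property. Let $\mu'$ be the product of $\varpi$ and a positive
smooth volume form on $M$. Let $\vre$ be a smooth $1$-form on $M$ with
$\|\vre\|_{C^4}<\vre_0$, and let
$$\gamma=\gamma_0+\rho^2q^\ell\vre,\qquad\iota_X\mu'=d\gamma.$$
Then $X$ generates a hyperbolic Bernoulli flow on $(M,\mu')$.
\end{prop}

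We begin the proof here and finish it in \S\ref{subsection: wm}. For any
smooth $1$-form $\Gamma$ we have
\begin{equation}\label{eq: divisible}
d(\varpi f^2\Gamma)=\varpi f\Big(f\,d\Gamma+
\sum_j(a_j+2)\frac{f}{f_j}\,df_j\wedge\Gamma\Big).
\end{equation}
Hence $X$ is smooth on $M$ and vanishes on $\partial M$. At the points of
$L$, the form $d\gamma$ is $2\sin s$ times the area form of the $z$-plane,
so $X$ is tangent to $L$. Thus $X$ generates a flow which preserves $\mu'$
and $M^\circ$.

By \eqref{eq: growth}, the derivatives of order at most $4$ of
$\Phi_*(\rho^2q^\ell\vre)$ are
$O(\|\vre\|_{C^4}\,(q\circ\Phi^{-1})^{\ell-C})$, with an exponent $C$ which
does not depend on $\ell$. Fix $\ell>C$. Then this form extends to a $C^4$
form on $N$, which vanishes on $Z$ together with its derivatives, and has
norm $O(\|\vre\|_{C^4})$. So $\Phi_*\gamma$ extends to a $C^4$ form
$\alpha'$ close to $\alpha$. Define $Y$ by
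\begin{equation}\label{eq: exact}
\iota_Y\nu=d\alpha'.
\end{equation}
Then $Y=Y_0$ at the points of $Z$. If $\vre_0$ is small, Proposition
\ref{prop: Anosov} applies to $Y$, and Lemma \ref{lem: model}(d) holds for
the foliations of $Y$. Let $\psi_t$ be the flow of $Y$.

Write $\Phi_*\mu'=m\nu$. The function $m$ is positive and smooth on
$N\sm Z$, and is integrable. Its derivatives of order at most $3$ are
$O(\delta^{-C})$. We have
$$\Phi_*X=Y/m.$$
Almost every orbit of $Y$ avoids $Z$, since $Z$ has codimension at least
two. So up to null sets, the flow of $X$ is the time change of $\psi_t$ in
which the segment from $x$ to $\psi_Tx$ takes time
$\int_0^Tm(\psi_tx)\,dt$. It is therefore ergodic, and it has positive
entropy by Abramov's formula.

In type (B), extend $X$ to a smooth vector field on a three-torus
containing $M$. In both types, Ruelle's inequality for the flow and its
inverse gives one positive and one negative Lyapunov exponent. So the flow
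is hyperbolic. By Proposition \ref{prop: Bernoulli}(i), it remains to
prove weak mixing.

\subsection{Weak mixing}\label{subsection: wm}
An eigenfunction of the flow of $X$ has constant modulus, and can be chosen
to satisfy its equation for all times on an invariant conull set. Thus
Proposition \ref{prop: flat} follows from the case $b=0$ of the next
claim. The general case will be needed in \S\ref{section: spheres}.

\begin{claim}\label{claim: wm}
Let $\lambda\in\R$, let $b:N\to\R$ be Lipschitz, and put $g=\lambda m+b$.
Suppose $F:N\to S^1$ is measurable, and
\begin{equation}\label{eq: eigen}
F(\psi_Tx)=\exp\Big(i\int_0^Tg(\psi_tx)\,dt\Big)F(x)
\end{equation}
for all $T$ and all $x$ in an invariant conull set. Then $\lambda=0$.
\end{claim}

Fix an arc $\sigma\subset\Sigma$ transverse to both weak foliations. We
say that a function has an {\em approximate limit} at a point if, after
rescaling small balls around the point to unit size, it converges in
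measure to a constant. This notion is invariant under $C^1$ changes of
coordinates.

\begin{lem}\label{lem: approx}
For almost every $p\in\sigma$ and every sufficiently large integer $K$,
the points $\psi_{K}p$ and $\psi_{-K}p$ lie outside $Z$, and $F$ has an
approximate limit at both of them.
\end{lem}

\begin{proof}
We treat $\psi_Kp$; the other point is handled by reversing time. Call $x$
{\em slow} if for every $\theta>0$ we have
$\delta(\psi_tx)\geq e^{-\theta t}$ for all large $t$. This is a property
of the weak stable leaf of $x$. The set of points which come within
distance $r$ of $Z$ in a unit time interval has volume $O(r)$. So by the
Borel--Cantelli lemma, almost every point is slow.

Choose a compact set, of more than half the total volume, on which $F$ is
continuous. Let $\mathcal G$ be the set of points which satisfy
\eqref{eq: eigen} and whose forward orbit visits this compact set with
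frequency greater than $1/2$. It is invariant and conull.

Suppose $x$ is slow and its forward orbit avoids $Z$. We show that
$F|_{\mathcal G}$ is Lipschitz on a neighborhood of $x$ in its weak stable
leaf. Let strong stable distances contract at rate $e^{-\chi t}$, and let
$|\nabla g|\leq C\delta^{-C_1}$ with $C_1\geq1$. Put $\theta=\chi/(2C_1)$.
For all $x'$ in a small neighborhood of $x$ in the leaf, we have
$\delta(\psi_tx')\geq ce^{-\theta t}$ for $t\geq0$. So if $x',x''$ are in
this neighborhood and on the same local strong stable leaf, then
$$\int_0^\infty|g(\psi_tx')-g(\psi_tx'')|\,dt
\leq C\dist(x',x'')\int_0^\infty e^{(C_1\theta-\chi)t}\,dt.$$
If moreover $x',x''\in\mathcal G$, both orbits lie in the compact set at
arbitrarily large common times $T$. Along these times,
$F(\psi_Tx')/F(\psi_Tx'')\to1$. By \eqref{eq: eigen},
$|F(x')-F(x'')|\leq C\dist(x',x'')$. Along flow lines near $x$, the
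Lipschitz bound is immediate from \eqref{eq: eigen}. This proves the
assertion.

The weak stable foliation is $C^1$ and transverse to $\sigma$. So for
almost every $p\in\sigma$, the leaf of $p$ consists of slow points, and
$\mathcal G$ is conull in it. Let $E_K$ be the set of such $p$ for which
the forward orbit of $\psi_Kp$ avoids $Z$. These sets increase with $K$,
and their union is conull in $\sigma$.

Use $C^1$ coordinates $(p,\xi)\in\sigma\times\R^2$ near $\psi_K\sigma$, in
which $(p,0)$ is the point $\psi_Kp$ and $p$ is constant on local leaves.
For $p\in E_K$, the function $F(p,\xi)$ has an essential limit $c(p)$ as
$\xi\to0$. By the theorems of Egorov and Lusin, there are compact sets
$E\subset E_K$ of almost full measure on which this convergence is uniform
and $c$ is continuous. If $p$ is a density point of such a set, Fubini's
theorem shows that $F$ has approximate limit $c(p)$ at $(p,0)$.
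\end{proof}

\begin{lem}\label{lem: delay}
Near each point of $\Sigma$ there are $C^1$ coordinates $(\varphi,t,y)$,
with $Y=\partial_t$ and $\Sigma=\{t=y=0\}$, such that for small $a>0$,
$$\int_{-a}^am(\varphi,t,y)\,dt=-\beta\log|y|+R(\varphi,y).$$
Here $\beta>0$ is a constant, and $R$ has finite limits as
$(\varphi,y)\to(\varphi_0,0^+)$ and as $(\varphi,y)\to(\varphi_0,0^-)$,
for each $\varphi_0$.
\end{lem}

\begin{proof}
In the coordinates of Lemma \ref{lem: model}(a) we have
$\nu=dt\wedge dy\wedge d\varphi$. By \eqref{eq: Phi}, $\Phi^*\nu$ is
$2|z|^2$ times the standard volume form in the coordinates $(z,s)$, up to
sign. So $|z|^2\,m\circ\Phi$ extends to a positive smooth function of
$(z,s)$. Let $e(s)$ be its value at $z=0$. Writing $u=t+iy$, we get
\begin{equation}\label{eq: density}
m=\frac{e(\arg u)}{|u|}+O(|u|^{-1/2}).
\end{equation}
Replace these coordinates by the flow box coordinates of $Y$ based on the
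annulus $\{t=0\}$. Since $Y=\partial_t$ on $\Sigma$, this changes $u$ by
$O(|u|^2)$, and \eqref{eq: density} still holds.

The error term in \eqref{eq: density} is continuous off $\Sigma$ and is
$O(|t|^{-1/2})$. By dominated convergence its integral has a limit as
$(\varphi,y)\to(\varphi_0,0)$. In the main term substitute $t=|y|\tau$. Its
integral becomes
$$\int_{|\tau|<a/|y|}\frac{e(\arg(\tau\pm i))}{\sqrt{1+\tau^2}}\,d\tau,$$
where $\pm$ is the sign of $y$. The numerator equals $e(0)+O(1/|\tau|)$ as
$\tau\to+\infty$, and $e(\pi)+O(1/|\tau|)$ as $\tau\to-\infty$. This gives
the lemma with $\beta=e(0)+e(\pi)$.
\end{proof}

\begin{proof}[Proof of Claim \ref{claim: wm}]
Since $Y$ is nowhere tangent to $\Sigma$, an orbit meets $\Sigma$ at
isolated times. In particular the orbit of $P$ meets $\sigma$ in a
countable set. Choose $p\in\sigma$ outside this set, and $K$, as in Lemma
\ref{lem: approx}. Put
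$$\tau(x)=\int_{-K}^Km(\psi_tx)\,dt.$$
By \eqref{eq: eigen} and the continuity of $b$, the function
$e^{i\lambda\tau}$ has an approximate limit $c_0$ at $p$, with $|c_0|=1$.

The orbit segment from $\psi_{-K}p$ to $\psi_Kp$ meets $\Sigma$ finitely
many times, and at least once. Apply Lemma \ref{lem: delay} at each
intersection. For almost every $x$ near $p$ we get
$$\tau(x)=-\sum_j\beta_j\log|y_j(x)|+R(x).$$
Here $\beta_j>0$, and the $y_j$ are $C^1$ functions which vanish at $p$ and
have nonzero differentials $l_j$ there. The function $R(x)$ has a limit as
$x\to p$ with the signs of the $y_j(x)$ fixed. Put
$\beta=\sum\beta_j>0$. In a chart at $p$, for every vector $\xi$ with
$\prod l_j(\xi)\neq0$, the limit
$$\lim_{r\to0^+}r^{i\lambda\beta}\,e^{i\lambda\tau(p+r\xi)}$$
therefore exists. On the other hand, $e^{i\lambda\tau(p+r\xi)}\to c_0$ in
measure on the unit ball. So $r^{i\lambda\beta}$ converges as $r\to0^+$,
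which forces $\lambda=0$.
\end{proof}

\subsection{Polynomial approximation}\label{subsection: poly}
Let $\ell$ be as in Proposition \ref{prop: flat}. Consider quadruples
$\dd=(w',v,h,\eta)$, where $w',v$ are smooth complex functions on $M$, $h$
is a smooth real function, and $\eta$ is a smooth $1$-form. Put
$w=1+f^\ell w'$ and $\zeta=wv$, and define
\begin{equation}\label{eq: formula}
\Gamma(\dd)=|w|^{2\ell}\kappa+f^\ell h\,\im(\bar\zeta\,d\zeta)
+f^\ell|w|^{2\ell}\eta.
\end{equation}
If the entries of $\dd$ are polynomial, so is $\Gamma(\dd)$.

\begin{lem}\label{lem: stable}
There is a quadruple $\dd_0$ with the following property. For $\dd$ close
to $\dd_0$ in the $C^\infty$ topology, there is a diffeomorphism $\Theta$
of $M$, equal to the identity near $\partial M$, such that
$$\Theta^*\big(\rho^2\Gamma(\dd)\big)=\gamma_0+\rho^2q^\ell\vre,$$
where $\vre$ is smooth and $\vre\to0$ in $C^\infty$ as $\dd\to\dd_0$.
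Moreover $(f|w|^2)\circ\Theta$ is the product of $q$ and a positive smooth
function.
\end{lem}

\begin{proof}
Let $w_0'=(w_0-1)/f^\ell$, which is smooth and vanishes near $\partial M$.
Choose $v_0$ and $h_0$ vanishing near $\partial M$, with
$$v_0=e^{iks},\qquad h_0=\frac{\sin s}{\rho^2f^\ell}\qquad\text{near }L.$$
Then $\zeta_0=w_0v_0$ equals $z$ near $L$. Define $\eta_0$ on $M^\circ$ by
the equation $\rho^2\Gamma(\dd_0)=\gamma_0$. By \eqref{eq: gamma0},
$\eta_0=0$ near $\partial M$, and $\kappa+f^\ell\eta_0=0$ near $L$. So
$\eta_0$ extends smoothly to $M$.

Fix a closed tubular neighborhood $T$ of $L$ on which all these formulas
hold. Given $\dd$ close to $\dd_0$, put $H=\rho^2f^\ell h$, which is close
to $\sin s$ on $T$. Define on $T$
$$z'=|\cos s+iH|^{1/2}\,\zeta,\qquad s'=\arg(\cos s+iH).$$
For a real function $a$ we have
$\im(\overline{a\zeta}\,d(a\zeta))=a^2\im(\bar\zeta\,d\zeta)$. Therefore
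\begin{equation}\label{eq: normal}
H\,\im(\bar\zeta\,d\zeta)=\sin s'\,\im(\bar z'\,dz').
\end{equation}
As $\dd\to\dd_0$, the map $(z',s')$ tends to $(z,s)$ in $C^\infty(T)$.
Interpolating its inverse with the identity by a fixed cutoff function, we
obtain diffeomorphisms $\Theta$ of $M$ which tend to the identity, are
supported in $T$, and satisfy $(z',s')\circ\Theta=(z,s)$ on a fixed smaller
neighborhood $T'$ of $L$.

On $T'$ we have $|w\circ\Theta|^2=a|z|^2$, where $a$ is smooth and tends to
$1$. Outside $T'$ the function $w\circ\Theta$ does not vanish. This gives
the last assertion.

It remains to estimate $\vre$. On $T'$, by \eqref{eq: gamma0} and
\eqref{eq: normal},
$$\Theta^*\big(\rho^2\Gamma(\dd)\big)-\gamma_0
=a^\ell|z|^{2\ell}\,\Theta^*\big(\rho^2(\kappa+f^\ell\eta)\big).$$
Here $\kappa+f^\ell\eta\to0$, and $\rho^2q^\ell=\rho^2f^\ell|z|^{2\ell}$
with $\rho^2f^\ell>0$. So $\vre$ is smooth on $T'$ and tends to zero there.

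On a fixed neighborhood of $\partial M$ we have $\Theta=\mathrm{id}$,
$q=f$ and $\gamma_0=\rho^2\kappa$. Thus
$$\vre=\frac{|1+f^\ell w'|^{2\ell}-1}{f^\ell}\,\kappa
+h\,\im(\bar\zeta\,d\zeta)+|w|^{2\ell}\eta.$$
The quotient is a polynomial in $f$, $w'$ and $\bar w'$ which vanishes for
$w'=0$. Since $w'$, $h$ and $\eta$ tend to zero on this neighborhood, so
does $\vre$. On the rest of $M$ the function $\rho^2q^\ell$ is bounded
below, and the convergence is clear.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
By the Weierstrass theorem, $\dd_0$ is a $C^\infty$ limit of quadruples of
polynomials with rational coefficients. (For $w'$ and $v$ this refers to
the real and imaginary parts.) Take such a quadruple $\dd$, so close to
$\dd_0$ that $\|\vre\|_{C^4}<\vre_0$ in Lemma \ref{lem: stable}. Put
$\Gamma=\Gamma(\dd)$, and define $X$ by \eqref{eq: X}. Since
$\rho^2=\varpi f^2$, the field $\Theta^*X$ is the one considered in
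Proposition \ref{prop: flat} for $\mu'=\Theta^*\mu$. So its flow, and hence
that of $X$, is hyperbolic and Bernoulli.
\end{proof}

\section{Group extensions and spheres}\label{section: spheres}
Let $X$ be the vector field just constructed. In type (B),
\eqref{eq: divisible} shows that $X$ is polynomial and that its components
are divisible by $f$. Its coefficients are rational if the $a_j$ and the
coefficients of the $f_j$ are rational.

\begin{prop}\label{prop: extension}
For every $k\geq2$ there is a polynomial map $A:M\to\so(k)$, divisible by
$f$, such that the flow
\begin{equation}\label{eq: extension}
\dot x=X(x),\qquad\dot g=A(x)g
\end{equation}
on $M\times\SO(k)$ is Bernoulli for the product of $\mu$ and Haar measure.
If $f$ has rational coefficients, so does $A$.
\end{prop}

\begin{proof}
Keep the notation of \S\ref{section: main}. We look for $A$ of the form
$(f|w|^2)^{\ell'}A_1$, where $w$ is the polynomial from
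\S\ref{subsection: poly}. Put
$$B=m\cdot(A\circ\Theta\circ\Phi^{-1}).$$
By \eqref{eq: growth} and the last assertion of Lemma \ref{lem: stable},
we can fix $\ell'$ so large that $A_1\mapsto B$ is a continuous linear map
from $C^3(M,\so(k))$ to $C^3(N,\so(k))$. Every smooth $B$ which vanishes
near $Z$ comes from a smooth $A_1$. Up to null sets, \eqref{eq: extension}
is a time change of the extension of $\psi_t$ by $B$.

We first find a smooth $B_0$, vanishing near $Z$, such that this extension
is ergodic for all $B$ in a $C^3$ neighborhood of $B_0$. In both cases
below, we suppose it is not ergodic and take $\pi$ and $F$ from Proposition
\ref{prop: Brin}.

Let $k=2$, and identify $B$ with a real function. Then $F$ is
circle-valued, and $F(\psi_Tx)=\exp(ij\int_0^TB(\psi_tx)dt)F(x)$ for some
integer $j\neq0$. Write $F=F_1e^{iu}$, with $F_1$ smooth and circle-valued
and $u$ real and continuous. Let $\omega=dF_1/(iF_1)$, a closed $1$-form.
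Then
$$j\int_0^TB(\psi_tx)\,dt=\int_0^T\omega(Y)(\psi_tx)\,dt
+u(\psi_Tx)-u(x).$$
Integrating over $N$ and using \eqref{eq: exact}, we find, as in
\cite{Sw},
$$j\int_NB\,\nu=\int_N\omega(Y)\,\nu=\int_N\omega\wedge d\alpha'=0.$$
So any $B_0$ with nonzero integral has the required property.

Let $k\geq3$. Fix a periodic point $p$ of $\psi_t$, of period $T$, and two
distinct orbits homoclinic to the orbit of $p$. On each of them choose a
point $x$ in the strong unstable leaf of $p$, and a time $\theta$ such that
$\psi_\theta x$ is in the strong stable leaf of $p$. Consider the limit
$$H=\lim_{j\to\infty}U_T(p)^{-j}\,U_{2jT+\theta}(\psi_{-jT}x)\,
U_T(p)^{-j}.$$
Consecutive terms differ by an exponentially small amount, uniformly for
$B$ in a $C^1$-bounded set. So the limit exists and is continuous in $B$.
We obtain two elements $H_1(B),H_2(B)$ of $\SO(k)$. The vector $F(p)$ is
fixed by $\pi(U_T(p))$. Since $F$ is continuous and $\pi$ is unitary, it
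is also fixed by $\pi(H_1)$ and $\pi(H_2)$. Hence $H_1$ and $H_2$ do not
generate a dense subgroup.

As $\SO(k)$ is compact, connected and semisimple, the pairs generating a
dense subgroup form a nonempty open set \cite{Fi}. Choose two small
disjoint flow boxes, away from $Z$ and from the orbit of $p$, such that the
first meets only the first homoclinic orbit and the second only the second,
each in a single arc. For $B_0$ supported in these boxes, $H_1$ and $H_2$
are the solutions of the linear equation along the two arcs, and can be
prescribed arbitrarily. We take them in the open set above.

In both cases, approximate the map $A_1$ corresponding to $B_0$ by a
polynomial with rational coefficients. Then \eqref{eq: extension} is
ergodic. To see that it is weakly mixing, take an eigenfunction with
eigenvalue $\lambda$. By ergodicity it is unique up to a scalar. Right
translations by $\SO(k)$ commute with the flow, so it has the form
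$F(x)\chi(g)$ for a character $\chi$. Transported to $N$, the function $F$
satisfies \eqref{eq: eigen}, with $b=0$ if $k\geq3$, and with $b$ an
integer multiple of $B$ if $k=2$. Claim \ref{claim: wm} gives $\lambda=0$.
Proposition \ref{prop: Bernoulli}(ii) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: spheres}]
It suffices to find fields with rational coefficients, since we may
rescale time.

For (i) with $n=3$, apply Theorem \ref{thm: main} to the round sphere
$S^3\subset\R^4$. Up to sign, $X$ is the vector field dual to the $3$-form
$d\Gamma\wedge\sum x_j\,dx_j$ on $\R^4$, so it is polynomial.

For $n\geq4$ put $k=n-2$. Let $M$ be the unit ball of $\R^3$, with
$f=1-|x|^2$ and $\varpi=f^{(k-2)/2}$. The map
$$\inte M\times S^{k-1}\to S^n\subset\R^3\times\R^k,\qquad
(x,e)\mapsto\big(x,\sqrt{f(x)}\,e\big),$$
is a diffeomorphism onto a conull open set. It sends the product of $\mu$
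and the round measure to a multiple of the round measure. The flow
$\dot x=X(x)$, $\dot e=A(x)e$ is a factor of \eqref{eq: extension}, so it
is Bernoulli. In the coordinates $(x,\xi)\in\R^3\times\R^k$ it becomes
$$\dot x=X(x),\qquad\dot\xi=\frac{(Xf)(x)}{2f(x)}\,\xi+A(x)\xi.$$
The right-hand side is polynomial, because $X$ is divisible by $f$. This
proves (i).

For (ii), let $W$ be the field on $S^n$ given by (i), and let $p$ be a
rational point of $S^n$ with $W(p)\neq0$. After a reflection with rational
entries, we may assume that $p$ is the north pole. In stereographic
coordinates $x\in\R^n$, the components of $W$ are rational functions whose
denominators are powers of $1+|x|^2$. So $V=(1+|x|^2)^{D_1}W$ is
polynomial for some integer $D_1\geq0$. It preserves the finite measure
$(1+|x|^2)^{-n-D_1}dx$.

A trajectory of $V$ which is not defined for all times must converge to
$p$. Since $W(p)\neq0$, it is then part of the $W$-orbit of $p$, and there
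are at most two such trajectories. Off this orbit the flow of $V$ is a time
change of the flow of $W$, so it is ergodic. The invariant measure is
equivalent to Lebesgue measure, so almost every trajectory is dense.
\end{proof}

\section{Examples}
We end by deriving the two corollaries stated in the introduction.

\subsection{Real algebraic three-manifolds}
\begin{proof}[Proof of Corollary \ref{cor: algebraic}]
Choose generators $g_1,\ldots,g_e$ of the ideal of $M$. For each set $I$ of
$d-3$ indices, the $3$-vector field $\Pi_I$ dual to
$\bigwedge_{j\in I}dg_j$ is polynomial and tangent to $M$. Since $M$ is
nonsingular, at each point some $\Pi_I$ is nonzero. Since $M$ is
orientable, there are smooth functions $c_I$ such that $\sum c_I\Pi_I$ is
nowhere zero. Approximating the $c_I$ by polynomials, we obtain a nowhere
vanishing polynomial $3$-vector field $\Pi$ on $M$.

Let $\mu$ be the real-analytic volume form with $\mu(\Pi)=1$, and apply
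Theorem \ref{thm: main}. The field $X$ is the contraction of $\Pi$ with
$d\Gamma$, so it is polynomial.
\end{proof}

\subsection{Containers with a no-slip boundary}
\begin{proof}[Proof of Corollary \ref{cor: noslip}]
For a body of type (B), including the ball of $\R^3$, apply Theorem
\ref{thm: main} with all $a_j=0$, and use \eqref{eq: divisible}.

For the ball of $\R^n$ with $n\geq4$, put $k=n-2$. Let $M$ be the body
defined by
$$f_1=x_3,\qquad f_2=1-x_1^2-x_2^2-x_3,$$
with $\varpi=x_3^{(k-2)/2}$. The map
$(x,e)\mapsto(x_1,x_2,\sqrt{x_3}\,e)$ identifies $\inte M\times S^{k-1}$
with a conull open subset of the unit ball of $\R^2\times\R^k$. It sends
the product measure to a multiple of Lebesgue measure. The Bernoulli flow
$\dot x=X(x)$, $\dot e=A(x)e$ becomes
$$\dot x_1=X_1(x),\qquad\dot x_2=X_2(x),\qquad
\dot\xi=\frac{X_3(x)}{2x_3}\,\xi+A(x)\xi,$$
where $x_3=|\xi|^2$. Both $X$ and $A$ are divisible by $f_1f_2$. So this
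field is polynomial, and it vanishes on the unit sphere. It preserves
Lebesgue measure on an open set, so its divergence vanishes identically.
\end{proof}

\end{document}
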